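# Polylogarithmic Competitiveness for Dynamic Minimum Linear Arrangement and Itinerant List Update

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dynamic minimum linear arrangement, $n$ items are kept in a list. A request for two items costs their distance, and an adjacent swap costs 1. The best known bounds on the randomized competitive ratio were $\Omega(\log n)$ and the trivial $O(n)$. We give a polynomial-time $O(\log^7 n)$-competitive algorithm for this problem and for itinerant list update. The same method gives the first polylogarithmic ratios for online balanced partitioning with arbitrary demands and augmentation $2+\varepsilon$, and for online bisection with augmentation $1+\varepsilon$.

## 1. Introduction

In **dynamic minimum linear arrangement** (DMLA), an algorithm maintains an ordering of $n$ items. A request is a pair of distinct items and costs their current distance. Swapping two adjacent items costs 1. Our online algorithm pays for each request before rearranging, while the offline optimum OPT may rearrange at any time. The adversary is oblivious.

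In **itinerant list update** (ILU), a request is a single item, to which a pointer must be brought. Pointer steps and adjacent swaps cost 1. Unlike in classical list update, the pointer does not return to the front.

**Previous results.** Olver, Pruhs, Schewior, Sitters and Stougie [1] introduced both problems and showed that they are essentially equivalent. They proved an $\Omega(\log n)$ lower bound for randomized online algorithms. They also gave an offline $O(\log^2 n)$-approximation, which Bienkowski and Even [2] improved to $O(\log n\log\log n)$.

Online, the only general upper bound has been $O(n)$, attained by never moving; see Dallot et al. [3]. That paper obtains $O(\log n)$ for a learning variant restricted to disjoint cliques or paths.

**Theorem 1.** DMLA and ILU have randomized polynomial-time online algorithms with expected cost $O(\log^7 n)\cdot(\mathrm{OPT}+n^2)$ on every request sequence.

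The randomized competitive ratio of both problems is therefore $\log^{\Theta(1)}n$.

In **online balanced partitioning**, $n\le mk$ items are placed on $m$ servers of capacity $k$. A request costs 1 if its two items are on different servers, and a migration costs 1. The online algorithm may be given larger servers than OPT. For fixed $\varepsilon>0$, the known results are as follows.

- For arbitrary demands, the best ratios are $O(k\log k)$ with capacity $(2+\varepsilon)k$ [4] and $O(n\log n)$ with capacity $(1+\varepsilon)k$ [5]. Deterministic algorithms have ratio $\Omega(k)$ [4].
- For requests restricted to a fixed ring, Räcke, Schmid and Zabrodin [6] achieve $O(\log^3 k)$ with capacity $(2+\varepsilon)k$.
- For bisection ($m=2$) on a ring, Basiak et al. [7] achieve $O(\log^2 n)$ with capacity $(3/2+\varepsilon)k$. They note that for arbitrary demands no randomized bound better than $O(n\log n)$ is known.

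**Theorem 2.** Let $1/n\le\varepsilon\le1$. For arbitrary demands there are randomized online algorithms with

- (a) capacity $(2+\varepsilon)k$, ratio $O(\varepsilon^{-2}\log^6 n)$, and polynomial running time;
- (b) capacity $(1+\varepsilon)k$ and ratio $O(m^2\varepsilon^{-2}\log^6 n)$.

Both ratios are against the dynamic optimum with capacity $k$, and the additive terms do not depend on the request sequence.

**Method.** We start from the key idea of the hitting game in [6], which builds on [8]. There, a cut edge is drawn from the gradient of a smooth minimum whose temperature equals the length scale. Movement is then paid for by the change in the smooth minimum.

We give every item its own smooth minimum at every scale. It is taken over the item's distances to possible cluster centers, measured in a forecast of OPT's geometry. The difficulty is that these distances, unlike request counts, move both up and down.

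For intuition, suppose the forecast is a martingale. Concavity then bounds the quadratic variation of the distances, weighted by how heavily each pair is used. Lazy copies of the distances turn this into a bound on total variation. The lazy copies violate the triangle inequality, so we repair them using shortest paths with $O(\log n)$ hops. Because the paths have few hops, a little noise makes the usage under lazy and true distances comparable, pair by pair (Lemma 6). Finally, defensive forecasting removes the martingale assumption.

Running times count real arithmetic, $\exp$, $\ln$ and sampling a uniform real as unit-cost operations. We write $x_+=\max(x,0)$.

## 2. An online clustering theorem

Let $V$ be the set of items. Fix integers $T\ge1$ and $M\ge\max\{2^{10},n(T+1)\}$, and put $L=\lceil\log_2M\rceil+2$.

A *point* $v^s$ is a copy of item $v$ at time $s$. Let $\Omega_t=\{v^s:v\in V,\ 0\le s\le t\}$, and let $E_t$ be the set of unordered pairs of distinct points of $\Omega_t$. We view metrics on $\Omega_t$ as vectors in $\mathbb R^{E_t}$. In inner products, vectors are padded with zeros.

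We are given nonempty polytopes of metrics $K_t\subseteq[1,M]^{E_t}$ and a nonempty set $\mathcal R\subset[1,M]$ of at most $M$ scales. In step $t=0,\dots,T$, the algorithm outputs a *forecast* $z_t\in K_t$ and, for each $R\in\mathcal R$, a labeling $c^R_t:V\to\Omega_t$. Before step $t\ge1$ it receives a request $(a_t,b_t)$. Dummy requests with $a_t=b_t$ are allowed.

Define $\chi_t\in\{0,1\}^{E_t}$ and $W_R$ by
$$\langle\chi_t,z\rangle=z(a_t^t,b_t^t)+\sum_{v\in V}z(v^{t-1},v^t),$$
$$W_R=\sum_{t=1}^T\Big(\mathbf 1[c_t^R(a_t)\ne c_t^R(b_t)]+|\{v:c_t^R(v)\neq c_{t-1}^R(v)\}|\Big).$$

A *comparator* is a vector $z^*\in\mathbb R^{E_T}$ whose restriction to each $E_t$ lies in $K_t$. Its cost is $\mathrm{cost}(z^*)=\sum_t\langle\chi_t,z^*\rangle$. We allow request $t$ and the restriction of $z^*$ to $E_t$ to depend on $z_0,\dots,z_{t-1}$. This freedom is used only in Section 6.

**Theorem 3.** There are an absolute constant $C$ and a randomized online algorithm with the following properties.

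1. If $c_t^R(u)=c_t^R(v)$, then $z_t(u^t,v^t)\le R$.
2. If $z_t(u^t,v^t)\le R/(84nL)$, then $c_t^R(u)=c_t^R(v)$.
3. For every comparator $z^*$,
$$\mathbb E\sum_{R\in\mathcal R}R\,W_R\le CL^6\sum_{R\in\mathcal R}\big(nR+\mathbb E\,\mathrm{cost}(z^*)\big).$$

The algorithm runs in time $M^{O(1)}$ if each $K_t$ has a linear description of size $M^{O(1)}$, possibly with auxiliary variables.

We derive Theorem 1 next and prove Theorem 3 in Sections 4 and 5.

## 3. Proof of Theorem 1

### 3.1 Linear arrangement

Split the input into phases of $T=n^2$ requests, padding the last phase with dummies. In each phase run Theorem 3 afresh, with $M=\max\{2^{10},2n^3\}$ and scales $R_j=2^jn$ for $0\le j\le J=\lceil\log_2n\rceil$.

Let $K_t$ consist of the metrics in $[1,M]^{E_t}$ satisfying the spreading constraints
$$\sum_{u\in V}\big(2R_j-z(u^t,v^t)\big)_+\le 4R_j^2/n\qquad\text{for all }v,j.\tag{1}$$
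Spreading metrics on time copies also underlie the offline algorithm of [2].

Let $\pi_t^*$ be the ordering in which OPT serves request $t$ of the phase. Let $\pi_0^*$ be the last such ordering of the previous phase, or the initial ordering. Dummy steps leave it unchanged. For distinct points put
$$z^*(u^s,v^t)=1+n|\pi_s^*(u)-\pi_t^*(v)|.$$
This metric satisfies (1), because $\sum_{i\in\mathbb Z}(2R_j-n|i|)_+=4R_j^2/n$. A swap moves two items by one position each, so
$$\mathrm{cost}(z^*)\le2n(n^2+\mathrm{OPT}_{\rm ph}),$$
where $\mathrm{OPT}_{\rm ph}$ is OPT's cost in the phase.

After step $t$, the algorithm sorts the items lexicographically by $(c_t^{R_J}(v),\dots,c_t^{R_0}(v),v)$, using fixed orders on points and items.

By property 1 and (1), a label class at level $j$ has at most $2^{j+2}$ items. So for $-1\le j\le J$, the items sharing given labels at all levels above $j$ form a contiguous block of at most $2^{j+3}$ items. This has two consequences.

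- Let $j$ be the highest level at which $a_t$ and $b_t$ have different labels, with $j=-1$ if there is none. Their distance in the new ordering is at most $2^{j+3}$.
- Let $j(v)$ be the highest level at which $v$ changes label, or $-1$. Suppose $u$ and $v$ change relative order and $j(v)\ge j(u)$. Then $j(v)\ge0$, and $u,v$ agree at all levels above $j(v)$. Hence the step needs at most $\sum_{v:j(v)\ge0}2^{j(v)+3}$ swaps.

The distance of the request in the old ordering is at most its new distance plus the number of swaps. Including at most $n^2$ swaps at step 0, the phase costs at most
$$5n^2+\frac{16}{n}\sum_jR_jW_{R_j}.$$
By property 3, the expectation is $O(L^7)(n^2+\mathrm{OPT}_{\rm ph})$. Every phase but the last has $\mathrm{OPT}_{\rm ph}\ge n^2$, since each request costs at least 1. Summing over phases proves the claim for DMLA.

### 3.2 Itinerant list update

We include a reduction for completeness; see also [1]. Our algorithm swaps only at the pointer, while OPT may swap anywhere.

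Discard immediate repetitions. Turn the remaining requests $r_1,r_2,\dots$ into the DMLA requests $(r_{t-1},r_t)$. One ILU operation changes the distance between the pointer and $r_{t-1}$ by at most 2. Hence $\mathrm{OPT}_{\rm DMLA}\le3\,\mathrm{OPT}_{\rm ILU}$.

Simulate the DMLA algorithm on a virtual list. To serve $r_t$, take the segment of the real list from $r_{t-1}$ to $r_t$, insertion-sort it into the virtual order, and walk to $r_t$. If the segment has length $s$ and contains $i$ inverted pairs, this costs $O(s+i)$.

An item between $r_{t-1}$ and $r_t$ in the real list either lies between them virtually or is inverted with one of them. So $s$ is at most their virtual distance plus $i$. The number of inversions between the two lists falls by $i$, and it rises by at most 1 per virtual swap. The total cost is therefore at most $n$ plus a constant times the simulated cost. ∎

## 4. Rounding an arbitrary sequence of metrics

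Fix a scale $R$, the requests, and *any* sequence of metrics $z_t\in[1,M]^{E_t}$. Put
$$\sigma=\frac R{4L},\quad\theta=\frac1L,\quad\gamma=\frac1{100L^3},\quad\lambda=1000L^4,\quad\eta=M^{-5},$$
$$Z=\sum_{t=1}^T\langle\chi_t,z_t\rangle,\qquad\Gamma=n\sigma L+21Z.$$

Operations on vectors are coordinatewise. Let $\psi_t=z_t^{1-\theta}$. This is a metric with entries in $[1,M]$, and $z_t/2\le\psi_t\le z_t$.

### 4.1 The smooth minimum

For a vector $f$ with entries in $\mathbb R\cup\{+\infty\}$, not all infinite, let
$$\operatorname{smin}f=-\sigma\ln\sum_r\exp(-f_r/\sigma),\qquad G(f)_r=\frac{\exp(-f_r/\sigma)}{\sum_s\exp(-f_s/\sigma)}.$$
The function $\operatorname{smin}$ is nondecreasing and concave, and its gradient is the probability vector $G(f)$. Part (a) below is our form of the movement bound of [6].

**Lemma 4.**

- (a) If $f\le f'$, then $\|G(f)-G(f')\|_1\le\frac2\sigma(\operatorname{smin}f'-\operatorname{smin}f)$.
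- (b) If $f,f'$ are finite and $\|f-f'\|_\infty\le d$, then $\|\ln G(f)-\ln G(f')\|_\infty\le2d/\sigma$ and $\|G(f)-G(f')\|_1\le4d/\sigma$.

*Proof.* (a) Let $h=(\operatorname{smin}f'-\operatorname{smin}f)/\sigma$. Then $G(f)\ge\exp(-h)G(f')\ge(1-h)G(f')$, so the total variation distance is at most $h$.

(b) The logarithms of the numerator and denominator each change by at most $d/\sigma$. For the last claim use $|x-y|\le(x+y)|\ln x-\ln y|$. ∎

### 4.2 Noisy paths with few hops

For $1\le i\le L$ and $e\in E_T$, draw independent variables $\zeta_{i,e}\in[0,1/(4L)]$ with density proportional to $\exp(-100L^2\zeta)$. This *noise* is drawn once. Let $\alpha_i=(1+3/L)^i\le21$.

Let $x\in\mathbb R_{>0}^{E_t}$. A *path* is a sequence $(u_0,\dots,u_L)$ in $\Omega_t$. Its $i$-th hop is free if $u_{i-1}=u_i$. Otherwise it costs
$$\alpha_i\exp(-\zeta_{i,e})\,x(e),\qquad e=\{u_{i-1},u_i\}.$$
Let $f_x(r,v)$ be the minimum cost of a path from $r$ to $v$, and set $f_x(r,v)=+\infty$ for $r\notin\Omega_t$.

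Call $x$ *admissible at time $t$* if $\exp(-\gamma)\psi_t\le x\le\psi_t$. Such an $x$ need not be a metric. The increasing multipliers, modeled on the distance smoothing of [9], compensate for this.

**Lemma 5.** If $x$ is admissible at time $t$, then for every noise and all $r,u,v\in\Omega_t$,
$$f_x(r,v)\ge z_t(r,v)/2,\qquad|f_x(r,u)-f_x(r,v)|\le21\,z_t(u,v).$$

*Proof.* An $i$-th hop of $\psi_t$-length $d$ costs between $\alpha_id/(1+1/L)\ge d$ and $\alpha_id$. The triangle inequality for $\psi_t$ gives the first claim.

Take a cheapest path from $r$ to $v$, with hop lengths $d_i=\psi_t(u_{i-1},u_i)$. For $1\le i<L$, replacing $u_i$ by $u_{i+1}$ cannot make it cheaper. Therefore
$$\frac{\alpha_id_i+\alpha_{i+1}d_{i+1}}{1+1/L}\le\alpha_i(d_i+d_{i+1}),$$
which rearranges to $d_{i+1}\le d_i/2$. Thus $d_L\le M/2^{L-1}<1$, so $u_{L-1}=v$. Redirecting the last hop to $u$ gives $f_x(r,u)\le f_x(r,v)+21z_t(u,v)$. The reverse inequality is symmetric. ∎

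For $s\le t$ and $x\in\mathbb R_{>0}^{E_t}$, define the potential
$$\Phi_s(x)=\sum_{v\in V}\mathbb E_\zeta\operatorname{smin}f_x(\cdot,v^s).$$
Since $f_x\ge0$ and $f_x(v^s,v^s)=0$, we have $-n\sigma L\le\Phi_s(x)\le0$. Increasing $x$, or restricting it to $E_s$, cannot decrease $\Phi_s(x)$.

Suppose $x_t$ is admissible at time $t$ for every $t$. Lemma 5 gives $\Phi_t(x_t)-\Phi_{t-1}(x_t)\le21\langle\chi_t,z_t\rangle$. Telescoping yields
$$\sum_{t=1}^T\big(\Phi_{t-1}(x_{t-1})-\Phi_{t-1}(x_t)\big)\le\Gamma.\tag{2}$$

### 4.3 Loads

For $x\in\mathbb R_{>0}^{E_t}$, consider the following experiment. Draw the noise. Each item $v$ then draws $r$ from $G(f_x(\cdot,v^t))$ and selects the lexicographically first cheapest path from $r$ to $v^t$.

The *load* $\mu_t(x)(e)$ is the expected sum of $\alpha_i\exp(-\zeta_{i,e})$ over all selected paths and all their hops $i$ that use $e$. This sum never exceeds $21nL\le M^2$.

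Loads are supergradients. Using concavity of $\operatorname{smin}$ and bounding $f_{x'}$ by the paths chosen for $x$, we get
$$\Phi_t(x')\le\Phi_t(x)+\langle\mu_t(x),x'-x\rangle\qquad\text{for }x,x'\in\mathbb R_{>0}^{E_t}.\tag{3}$$

The next lemma is the central step. It shifts the noise, as in follow-the-perturbed-leader [10], but only along a single path.

**Lemma 6.** If $x$ is admissible at time $t$, then $\mu_t(x)\le3\mu_t(\psi_t)+\eta$ in every coordinate.

*Proof.* Call the noise *good* if every coordinate is at most $1/(4L)-\gamma$. A given coordinate violates this with probability at most $\exp(-25L+1/L)\le M^{-24}$. There are at most $M^3$ coordinates. So noise that is not good contributes at most $M^2M^{-21}\le\eta$ to any load.

Fix an item $v$ and a path $P$ from $r$ to $v^t$. Define a translation $\zeta\mapsto\zeta'$ as follows: for each nontrivial hop $i$ of $P$, using pair $e$, add $\ln(\psi_t(e)/x(e))\in[0,\gamma]$ to $\zeta_{i,e}$. For good $\zeta$, the vector $\zeta'$ lies in the support. Its density is at least $\exp(-100L^2\cdot L\gamma)=\exp(-1)$ times that of $\zeta$.

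Compare $(x,\zeta)$ with $(\psi_t,\zeta')$. The cost of $P$ is the same in both, and no path becomes cheaper. So if $P$ was the first cheapest path from $r$ to $v^t$, it remains so, and the probability of drawing $r$ does not decrease. Each coefficient $\exp(-\zeta_{i,e})$ shrinks by a factor of at most $\exp(\gamma)$.

Integrate over good noise. The contribution of $P$ to any coordinate of $\mu_t(x)$ is at most $\exp(1+\gamma)\le3$ times its contribution to $\mu_t(\psi_t)$. Summing over $v$ and $P$ finishes the proof. ∎

The algorithm uses *estimates* $p_t\in[\eta,M^3]^{E_t}$, which we regard as fixed in this section. They are *accurate* if
$$\eta\le p_t-\mu_t(\psi_t)\le3\eta\qquad\text{for all }t.$$

On $E_{t-1}$ define
$$\delta_t=z_t/z_{t-1}-1,\qquad S_t=\min(\delta_t^2,|\delta_t|),$$
and let $\mathcal S=\sum_{t=1}^T\langle p_{t-1}\psi_{t-1},S_t\rangle$. This is the load-weighted quadratic variation.

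**Lemma 7.** If the estimates are accurate, then
$$\mathcal S\le12L\Big(\Gamma+1+(1-\theta)\sum_{t=1}^T\langle p_{t-1}\psi_{t-1},\delta_t\rangle\Big).$$

*Proof.* The function $h(d)=1+(1-\theta)d-(1+d)^{1-\theta}$ is convex on $(-1,\infty)$. It has $h(0)=h'(0)=0$, and $h''\ge\theta/6$ on $(-1,1]$. Hence $h(d)\ge\frac\theta{12}\min(d^2,|d|)$. On $E_{t-1}$ this gives
$$\psi_t-\psi_{t-1}\le\psi_{t-1}\big((1-\theta)\delta_t-\tfrac\theta{12}S_t\big).$$

Restrict $\psi_t$ to $E_{t-1}$ and apply (3). By accuracy,
$$\Phi_{t-1}(\psi_t)-\Phi_{t-1}(\psi_{t-1})\le\langle p_{t-1},\psi_t-\psi_{t-1}\rangle+3\eta M^3.$$
Sum over $t$. The left side is at least $-\Gamma$ by (2), and $3\eta M^3T\le1$. Substituting the first display and rearranging proves the lemma. ∎

### 4.4 Lazy lengths

We now define lengths $\ell_t$ that stay close to $\psi_t$ but increase little. Let $Q_t=p_t\psi_t/\eta\in[1,M^9]^{E_t}$. Set $Y_t(e)=1$ at the first time that $e\in E_t$. At later times set
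$$q_t=\frac{\psi_t}{\psi_{t-1}},\qquad\bar q_t=\min(q_t,1+1/\lambda),\qquad Y_t=\max(1,\bar Y_{t-1}\bar q_t^{\,\lambda}).$$
At all times put
$$\bar Y_t=\min(Y_t,Q_t),\qquad\ell_t=\psi_tY_t^{-1/\lambda}.$$

We have $1\le Y_t\le3M^9\le\exp(10L)=\exp(\lambda\gamma)$. So $\ell_t$ is admissible at time $t$, whether or not the estimates are accurate.

**Lemma 8.** The weighted increase $I=\sum_{t=1}^T\langle p_{t-1},(\ell_t-\ell_{t-1})_+\rangle$ satisfies
$$I\le4\lambda\mathcal S+1+(1-\theta)\eta\sum_{t=1}^T\langle\bar Y_{t-1},\delta_t\rangle.$$

*Proof.* Fix a pair, and consider the times after its first appearance. By definition, $\ell_t/\ell_{t-1}\le h_1h_2$, where
$$h_1=q_t/\bar q_t\ge1,\qquad h_2=(Y_{t-1}/\bar Y_{t-1})^{1/\lambda}\in[1,2].$$

If $h_1>1$, then $\delta_t\ge q_t-1>1/\lambda$, so $h_1-1\le\delta_t\le\lambda S_t$. If $h_2>1$, then $\bar Y_{t-1}=Q_{t-1}$, and Bernoulli's inequality gives $h_2-1\le(Y_{t-1}-\bar Y_{t-1})/(\lambda Q_{t-1})$. Since $\ell_{t-1}\le\psi_{t-1}$,
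$$p_{t-1}(\ell_t-\ell_{t-1})_+\le2\lambda\,p_{t-1}\psi_{t-1}S_t+\frac\eta\lambda(Y_{t-1}-\bar Y_{t-1}).\tag{4}$$

The sequence $Y$ starts at 1 and never goes below 1. Therefore
$$\sum_t(Y_{t-1}-\bar Y_{t-1})\le\sum_t(Y_t-\bar Y_{t-1})\le T+\sum_t\bar Y_{t-1}(\bar q_t^{\,\lambda}-1).$$

The second derivative of $u^\lambda$ is at most $3\lambda^2$ on $(0,1+1/\lambda]$. Also $\bar q_t-1\le(1-\theta)\delta_t$ and $|\bar q_t-1|\le\min(1,|\delta_t|)$. Taylor's theorem gives
$$\bar q_t^{\,\lambda}-1\le\lambda(1-\theta)\delta_t+2\lambda^2S_t.$$

Insert these bounds into the sum of (4), and use $\eta\bar Y_{t-1}\le p_{t-1}\psi_{t-1}$ in the term containing $S_t$. Summing over pairs, with $\eta TM^2\le1$, proves the lemma. ∎

The *fractional label* of item $v$ at time $t$ is the distribution
$$\rho_{t,v}=G\big(f_{\ell_t}(\cdot,v^t)\big).$$

**Lemma 9.** If the estimates are accurate, then
$$\sigma\sum_{t=1}^T\sum_v\mathbb E_\zeta\|\rho_{t,v}-\rho_{t-1,v}\|_1\le12I+6\Gamma.$$

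*Proof.* Let $\ell_t^+=\max(\ell_{t-1},\ell_t)$ on $E_{t-1}$. Pass from $\rho_{t-1,v}$ to $\rho_{t,v}$ in three stages:

1. Raise the lengths from $\ell_{t-1}$ to $\ell_t^+$.
2. Lower them to $\ell_t$, adding the new points.
3. Move the target from $v^{t-1}$ to $v^t$.

The first two stages change $f(\cdot,v^{t-1})$ monotonically. Put
$$U_t=\Phi_{t-1}(\ell_t^+)-\Phi_{t-1}(\ell_{t-1}),\qquad D_t=\Phi_{t-1}(\ell_t^+)-\Phi_{t-1}(\ell_t).$$
By Lemmas 4 and 5, the left side of the claim is at most $2\sum_t(U_t+D_t)+84Z$.

By (2), $\sum_tD_t\le\sum_tU_t+\Gamma$. By Lemma 6, $\mu_{t-1}(\ell_{t-1})\le3p_{t-1}$, so (3) gives $\sum_tU_t\le3I$. Finally, $84Z\le4\Gamma$. ∎

### 4.5 Integral labels

To obtain property 2, we first fuse nearly equal values by one-dimensional convex clustering [11]. For $\xi\in\mathbb R^V$, let $\mathcal P(\xi)$ be the minimizer $y$ of
$$\frac12\sum_v(y_v-\xi_v)^2+\frac1n\sum_{\{u,v\}}|y_u-y_v|.$$

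**Lemma 10.** With $y=\mathcal P(\xi)$ and $y'=\mathcal P(\xi')$:

- (a) $|y_v-\xi_v|\le1$;
- (b) $|y_u-y_v|\le(|\xi_u-\xi_v|-2/n)_+$;
- (c) $\|\exp y-\exp y'\|_1\le3\|\exp\xi-\exp\xi'\|_1$.

*Proof.* Optimality gives
$$y_u=\xi_u-\frac1n\sum_{w\ne u}s_{uw},$$
where $s_{uw}=-s_{wu}\in[-1,1]$, and $s_{uw}=1$ if $y_u>y_w$. This proves (a).

If $y_u>y_v$, then $s_{uw}\ge s_{vw}$ for every other $w$, and $s_{uv}-s_{vu}=2$. So $y_u-y_v\le\xi_u-\xi_v-2/n$, which proves (b).

For (c), sum the optimality condition over a maximal block of items with equal $y$. Their common value is the mean of $\xi$ on the block, plus a constant depending only on the weak ordering of $y$.

Now move $\exp\xi$ linearly to $\exp\xi'$. The proximal map $\mathcal P$ is Lipschitz, and there are finitely many weak orderings. So at almost every moment, $\dot y_v$ is the mean of $\dot\xi$ on the block of $v$. Hence
$$\sum_v\exp(y_v)|\dot y_v|\le\sum_v\exp(y_v)|\dot\xi_v|\le3\sum_v\exp(\xi_v)|\dot\xi_v|.$$
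Integrating proves (c). ∎

The proof of (b) shows that $\mathcal P$ preserves the order of coordinates. It can therefore be computed by sorting and isotonic regression.

For each $r\in\Omega_t$, apply $\mathcal P$ to $(\ln\rho_{t,v}(r))_{v\in V}$ and call the result $(y_{t,v}(r))_{v\in V}$. Define
$$w_{t,v}(r)=\Big(\exp y_{t,v}(r)-\frac1{6M}\Big)_+,$$
and let $w_{t,v}(r)=0$ outside $\Omega_t$. Lemma 10(a) gives $\|w_{t,v}\|_1\ge1/3-1/6=1/6$.

As in exponential-shift clustering [12], draw independent unit exponentials $X_r$, $r\in\Omega_T$, once, and set
$$c_t^R(v)=\arg\min_rX_r/w_{t,v}(r).$$

Two such weight vectors $w,w'$ both select a point $r$ of their common support with probability
$$\Big(\sum_s\max\Big\{\frac{w(s)}{w(r)},\frac{w'(s)}{w'(r)}\Big\}\Big)^{-1}\ge\frac{\min\{w(r),w'(r)\}}{\sum_s\max\{w(s),w'(s)\}}.$$
Summing over $r$ gives
$$\Pr[w\text{ and }w'\text{ select different points}]\le6\|w-w'\|_1.\tag{5}$$

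**Property 1.** If $v$ has label $r$, then $\rho_{t,v}(r)\ge1/(18M)$. Also $\rho_{t,v}(r)\le\exp(-f_{\ell_t}(r,v^t)/\sigma)$, since the normalizing sum is at least 1. By Lemma 5,
$$z_t(r,v^t)\le2\sigma\ln(18M)\le2\sigma L=R/2.$$
The triangle inequality gives property 1.

**Property 2.** Lemmas 4(b) and 5 give
$$\|\ln\rho_{t,u}-\ln\rho_{t,v}\|_\infty\le42\,z_t(u^t,v^t)/\sigma.\tag{6}$$
If $z_t(u^t,v^t)\le R/(84nL)$, the right side is at most $2/n$. Lemma 10(b) then gives $w_{t,u}=w_{t,v}$, so the labels agree.

**Proposition 11.** Define
$$g_t^R=864L(1-\theta)\,\frac{48\lambda L\,p_t\psi_t+\eta\bar Y_t}{z_t}\in\mathbb R^{E_t}.$$
If the estimates are accurate, then for an absolute constant $C_0$,
$$R\,\mathbb E_{\zeta,X}W_R\le C_0L^6(nR+Z)+\sum_{t=1}^T\langle g^R_{t-1},z_t-z_{t-1}\rangle.\tag{7}$$

*Proof.* By (6) and Lemma 10(a,b),
$$\|w_{t,u}-w_{t,v}\|_1\le\sum_r\big(\exp y_{t,u}(r)+\exp y_{t,v}(r)\big)|y_{t,u}(r)-y_{t,v}(r)|\le\frac{252\,z_t(u^t,v^t)}{\sigma}.$$
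So by (5), separated requests contribute $O(LZ)$ to $R\,\mathbb EW_R$.

By (5) and Lemma 10(c), the expected number of label changes is at most $18\sum_{t,v}\mathbb E\|\rho_{t,v}-\rho_{t-1,v}\|_1$. For newly added points $r$, use Lemma 10(a) in place of (c). By Lemma 9 and $R=4L\sigma$, label changes contribute at most $864LI+432L\Gamma$.

Now substitute Lemma 8 and then Lemma 7. The terms linear in $\delta_t$ add up to exactly the last sum in (7). The remaining terms are $O(\lambda L^2)(\Gamma+1)=O(L^6)(nR+Z)$. ∎

## 5. Choosing the forecasts: proof of Theorem 3

The last sum in (7) would have mean zero if the forecasts formed a martingale. We control it by defensive forecasting [13], solving an expected variational inequality in each step by regret minimization [14, 15].

Put $\beta=C_0L^6|\mathcal R|$ and $g_t=\sum_Rg_t^R$ for $0\le t<T$. Set $g_{-1}=g_T=0$ and $\chi_0=0$. Define
$$F_t=\beta\chi_t+g_{t-1}-g_t\in\mathbb R^{E_t}.$$
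Its entries are bounded in absolute value by $M^{O(1)}$. Summation by parts gives, for every $z^*$,
$$\beta Z+\sum_{t=1}^T\langle g_{t-1},z_t-z_{t-1}\rangle=\beta\,\mathrm{cost}(z^*)+\sum_{t=0}^T\langle F_t,z_t-z^*\rangle.\tag{8}$$

**Evaluating a candidate.** Given the past and a candidate $z\in K_t$ for $z_t$, do the following for each $R$. Repeat the experiment of Section 4.3 with lengths $z^{1-\theta}$ and fresh noise. Let $p_t$ be the empirical mean load plus $2\eta$; it always lies in $[\eta,M^3]^{E_t}$. Then compute $Y_t$ and $g_t^R$. This determines the value that $F_t$ would take.

**Step $t$.** We use the guarantee of projected online gradient descent [16]. On a compact convex set of diameter $d$, against any adaptively chosen loss vectors of norm at most $B$, its average regret after $N$ rounds is $O(dB/\sqrt N)$.

Run it on $K_t$. In round $j$, evaluate its current point $z^{(j)}$ as a candidate, and feed the resulting vector $F^{(j)}$ back as the loss. For some $N=M^{O(1)}$,
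$$\frac1N\sum_{j=1}^N\langle F^{(j)},z^{(j)}-z\rangle\le\frac1{T+1}\qquad\text{for all }z\in K_t.\tag{9}$$
Choose $j$ uniformly at random, and adopt $z_t=z^{(j)}$ together with the estimates computed for that candidate. Then produce the labels as in Section 4.

**Analysis.** Properties 1 and 2 were proved in Section 4.5 and do not require accuracy.

The restriction of $z^*$ to $E_t$ lies in $K_t$ and is determined before $j$ is drawn. By (9), the last sum in (8) therefore has expectation at most 1.

The noise and exponentials used for the labels are independent of all forecasts, estimates and requests. So we may condition on the latter and apply (7).

If some estimate is inaccurate, (7) fails by at most $M^{O(1)}$. The number of estimated coordinates is $M^{O(1)}$, independently of the sample size. By Hoeffding's inequality, polynomially many samples make the total expected loss from inaccuracy at most 1.

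Summing (7) over $R$ and using (8),
$$\mathbb E\sum_RR\,W_R\le C_0L^6\sum_R\big(nR+\mathbb E\,\mathrm{cost}(z^*)\big)+2.$$
This proves property 3.

Each step uses polynomially many shortest-path computations, isotonic regressions and projections onto $K_t$. Before each projection, round the point to $O(\log M)$ bits; with a large enough constant, (9) is preserved. Each projection is then a rational convex quadratic program of polynomial size, which is solvable in polynomial time. ∎

## 6. Proof of Theorem 2

In partitioning, OPT may pay nothing for arbitrarily long stretches. Phases therefore cannot be defined by counting all requests. We use property 2 to skip requests that are free.

We may assume $k\le n$. Let $\kappa=4/\varepsilon$ in case (a) and $\kappa=2n/(\varepsilon k)\le2m/\varepsilon$ in case (b). In both cases $2\le\kappa\le4n^2$. For a large integer constant $C_1$, put
$$T=C_1n^4,\quad\Delta=nT,\quad M=2nT,\quad R=\frac\Delta\kappa,\quad R'=\frac R{84nL},\quad\mathcal R=\{R,R'\}.$$

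A sequence of capacity-$k$ assignments induces a metric on points. Distinct points are at distance 1 if they have the same server, and $1+\Delta$ otherwise. We choose $K_t$ to contain all induced metrics.

- In case (a), $K_t$ consists of the metrics in $[1,M]^{E_t}$ with $\sum_u(\Delta-z(u^t,v^t))_+\le k\Delta$ for all $v$.
- In case (b), $K_t$ is the convex hull of the induced metrics. We claim no running-time bound in this case.

The algorithm keeps each label class of scale $R$ on a single server.

### 6.1 Filtering requests

Suppose step $t$ is the latest step, and a request $(a,b)$ arrives. If $z_t(a^t,b^t)\le R'$, the request is free by property 2, and we skip it. Otherwise we *forward* it as request $t+1$. After $T$ forwarded requests, a new phase begins. For the analysis, pad the final, incomplete phase with dummies.

Before a forwarded request, its two items have different labels at scale $R'$, by property 1. Either one of these labels changes or they remain different. So each forwarded request adds at least 1 to $W_{R'}$. By the same reasoning, each request that the algorithm pays for adds at least 1 to $W_R$.

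Condition on the forecasts of earlier phases. Let $z^*$ be induced by the assignments in which OPT serves the forwarded requests. At time 0 use the last such assignment of the previous phase, or the initial assignment. Dummy steps leave the assignment unchanged.

The position of the $t$-th forwarded request in the input depends only on $z_0,\dots,z_{t-1}$, so $z^*$ is a valid comparator. Its cost is at most $\Delta(2+\mathrm{OPT}_{\rm ph})$. Dividing property 3 by $R$ gives
$$\mathbb E\Big[W_R+\frac{W_{R'}}{84nL}\Big]\le2CL^6\kappa\,\mathbb E\,\mathrm{OPT}_{\rm ph}+A,\qquad A=2CL^6(n+2\kappa).$$

Since $L=O(\log(C_1n))$, we can choose $C_1$ so that $R'\ge1$ and $T/(84nL)\ge A+n$. Every complete phase has $W_{R'}\ge T$. Summing over phases,
$$\mathbb E\sum_{\text{phases}}(W_R+n)\le2CL^6\kappa\,\mathrm{OPT}+A+n.\tag{10}$$

Count the start of a phase as $n$ label changes, with all classes new. Then (10) bounds both the service cost and the number of label changes. It remains to maintain the capacities using $O(\kappa)$ amortized migrations per label change.

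### 6.2 Placing the classes

An item that changes label moves to the server of its new class. New classes go to arbitrary servers. After all label changes of a step, we rebalance.

**Case (a).** By property 1 and the definition of $K_t$, a class has at most $k\Delta/(\Delta-R)\le(1+\varepsilon/3)k$ items.

We adapt the scheduling procedure of [6]. If a server has load $h>(2+\varepsilon)k$, remove all its classes. Place them one at a time on a least loaded server. That server has load at most $k$ beforehand, so at most $(2+\varepsilon/3)k$ afterwards.

Consider the potential $\sum_{\text{servers}}\big(\text{load}-(2+\varepsilon/3)k\big)_+$, which is initially zero. A label change raises it by at most 1. Rebalancing costs at most $h$ and lowers it by at least $2\varepsilon h/9$. So the amortized cost per label change is $O(1/\varepsilon)=O(\kappa)$.

**Case (b).** Write $z_t$ as a convex combination of induced metrics. This defines a random capacity-$k$ assignment at time $t$. Fix a representative of each class.

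By property 1, an item is separated from its representative with probability at most $R/\Delta=1/\kappa$. So some capacity-$k$ assignment separates at most $n/\kappa=\varepsilon k/2$ items from their representatives. Placing each class on its representative's server in that assignment gives loads of at most $(1+\varepsilon/2)k$.

Switch to such a placement whenever some load exceeds $(1+\varepsilon)k$. A switch costs at most $n$, and more than $\varepsilon k/2$ label changes have occurred since the previous switch or the start. So the amortized cost per label change is again $O(\kappa)$.

In both cases, (10) gives competitive ratio $O(\kappa^2\log^6n)$. ∎

## 7. What remains open

The exact exponent for DMLA and ILU lies between 1 and 7. Our algorithms have additive terms, and their polynomial running times have high degree. For partitioning, we do not obtain a ratio polylogarithmic in $k$ alone, and we do not address exact capacities.
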